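\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[letterpaper,margin=1.18in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}

\title[Rudin's conjecture for sixth powers]
 {Rudin's Conjecture for Sixth Powers, and for All Powers up to a Double Logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove unconditionally that, when $6$ divides $k$, the largest number of
$k$th powers in an $N$-term arithmetic progression is $\gamma_kN^{1/k}+O(1)$,
with an explicit constant $\gamma_k$. For every $k\ge2$, squares included, the
same upper bound holds with an error that is doubly logarithmic in the common
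difference $q$. A progression containing many powers gives a rational point on
an abelian cover of the line, and each prime factor of $q$ selects a point of
one fixed fibre. An equivariant Thue--Siegel argument shows that, for large
$q$, these selections are balanced with better than square-root error. A random
cut argument shows that this is impossible once the number of powers exceeds a
multiple of $\log\log q$. For sixth powers, modularity bounds $\log q$ by a
power of $N$, which completes the proof.
\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $k\ge2$. Write $Q_k(N;q,a)$ for the number of indices
$0\le n<N$ at which $a+qn$ is the $k$th power of a nonnegative integer, and
$Q_k(N)$ for its maximum over all integers $a$ and $q\ne0$. Rudin \cite{Rudin}
conjectured that $Q_2(N)\ll N^{1/2}$. The corresponding conjecture for higher
powers is $Q_k(N)\ll N^{1/k}$; Bourgain and Demeter \cite{BD} state it with a
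logarithmic loss allowed.

Let $\omega(q)$ count the distinct prime factors of $q$, let $r_k(q)$ count the
solutions of $x^k\equiv1\pmod q$, and put
\[
 \gamma_k=\max_{q\ge1}\ r_k(q)\,q^{1/k-1}.
\]
The maximum exists because $r_k(q)\le2k^{\omega(q)}$. For example
$\gamma_2=\sqrt{8/3}$, attained at $q=24$, and $\gamma_6=6\cdot7^{-5/6}$,
attained at $q=7$.

\begin{theorem}\label{thm:six}
If $6\mid k$, then $Q_k(N)=\gamma_kN^{1/k}+O_k(1)$.
\end{theorem}

\begin{theorem}\label{thm:all}
For every $k\ge2$ and all $N$, $a$ and $q\ne0$,
\[
 Q_k(N;q,a)\le\gamma_kN^{1/k}+O_k\bigl(\log(2+\omega(q))\bigr).
\]
Moreover, there is $C=C(k)$ such that, for $N\ge3$, $q\ge1$ and $\gcd(a,q)=1$,
\begin{equation}\label{eq:refined}
 Q_k(N;q,a)\le\frac{r_k(q)}{q^{1-1/k}}\,N^{1/k}+N^{C/\log\log N}
 +C\log(2+\omega(q)).
\end{equation}
When $6\mid k$, the last term of \eqref{eq:refined} may be omitted.
\end{theorem}

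Thus no progression beats $7n+1$ by more than a bounded number of sixth powers,
and a primitive progression with $q\ge N^{1/5}$ contains only $N^{o(1)}$ of
them. For squares we obtain $\sqrt{8N/3}+O(\log\log(3|q|))$. When $6\nmid k$,
and in particular for Rudin's original case $k=2$, we fall short of a bound
independent of $q$. The conjectured order is then proved for all $q$ with at
most $\exp(N^{1/k})$ prime factors, and so for $|q|\le\exp\exp(N^{1/k})$.

Both theorems rest on the following bound for the common difference.

\begin{theorem}\label{thm:height}
For each prime $\ell$ there is $C=C(\ell)$ with the following property. If
$N\ge3$, $q\ge1$, $\gcd(a,q)=1$ and
\[
 Q_\ell(N;q,a)>C\bigl(\log(2+\omega(q))+\log\log N\bigr),
\]
then $\log q\le C(\log N)^{26}$.
\end{theorem}

\medskip
\noindent\textbf{Related work.}
For squares, the exponent $2/3$ is due to Bombieri, Granville and Pintz
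\cite{BGP}, who also suggested the exponent $1/2$ for $k\ge4$. The exponent
$3/5$ is due to Bombieri and Zannier \cite{BZ}. Bourgain and Demeter \cite{BD}
bounded $Q_k(N;q,a)$ by $N^{1/k}$ times a power of the number of divisors of
$q$; see also \cite{Novakovic}. Hajdu and Tengely \cite{HT} found the
asymptotically best progressions when $a$ and $q$ are fixed and $N\to\infty$.
Kravatskiy \cite{Kravatskiy} deduced Rudin's conjecture from $abc$, and Croot,
Mao and Yip \cite{CMY} have nearly sharp conditional bounds for $k\ge4$.

An effective Mordell bound, linear in the height of the curve, has been
announced; it is recorded as an assumption in \cite{Cuboids}. It would imply
Theorem~\ref{thm:six} for every $k$. We have not seen its proof, and nothing
below depends on it.

\medskip
\noindent\textbf{Relation to earlier approaches.}
The plan of bounding $q$ and then counting solutions of a congruence comes from
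Cilleruelo and Granville \cite{CG}. Viewing primes as weighted cuts of a set of
solutions is taken from \cite{Kravatskiy}. That the weights are roughly balanced
is an instance of Weil's decomposition theorem, which Bombieri \cite{Weil}
connected with Runge's method. Its usual error term is the square root of the
height. This is also the size of a random fluctuation, so it gives no
contradiction.

The new step, Proposition~\ref{prop:balance}, improves that error by a power of
the degree of the cover. We use a divisor of the type introduced by Vojta
\cite{Vojta}, with the diagonal replaced by a weighted sum of the graphs of all
covering automorphisms. The constant progression serves as an anchor point, as
in Bombieri's Thue--Siegel principle \cite{TSD}, and the automorphisms multiply
the number of points in Dyson's lemma, as in its equivariant form \cite{Gm}. Our
zero estimate is a variant of the one in \cite{Dyson}, and we include its proof.
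For sixth powers we follow Alp\"oge's idea \cite{Alpoge} of bounding rational
points through a compact arithmetic triangle group, and we quote a height bound
of von K\"anel and Kret \cite{vKK}. The difference product in the last section
is a standard device for polynomial congruences; compare \cite{KS}.

\section{Labels at the primes dividing the difference}\label{sec:labels}

Sections \ref{sec:labels}--\ref{sec:cuts} prove Theorem~\ref{thm:height}, and
their implied constants depend only on $\ell$. Let $m\ge2$, and suppose that
$a+qn$ is a positive $\ell$th power at distinct indices
$n_0,\ldots,n_m\in[0,N)$. Put
\[
 \xi=\frac{q}{\ell^2(a+qn_0)},\qquad c_i=\ell^2(n_i-n_0),\qquad
 H=\ell^2N,\qquad \LL=m\log H.
\]
Then $1+c_i\xi=\theta_i^\ell$ with $\theta_i\in\Q^\times$ for $1\le i\le m$. The
logarithmic Weil height $h=h(\xi)$ is at least $\log q-2\log\ell$. The factor
$\ell^2$ ensures that the binomial series $(1+c_iz)^{1/\ell}$ lies in $\Z[[z]]$.

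Let $\zeta$ be a primitive $\ell$th root of unity and $K=\Q(\zeta)$. For a place
$v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value,
and put $\kappa_v=[K_v:\Q_v]/[K:\Q]$. Call $v$ \emph{near} if it is finite and
$|\xi|_v<1$, or archimedean and $|\xi|_v\le1/(4H)$. There are at most
$W=\ell(1+\omega(q))$ near places. Give each the weight
$w_v=-\kappa_v\log|\xi|_v$, and let $w$ be the total weight. Then
\begin{equation}\label{eq:weights}
 w_v\ge(\log2)/\ell,\qquad h-\log(4H)\le w\le h.
\end{equation}
At a near place the binomial series converge at $z=\xi$. Define the \emph{label}
$s_v\in\F_\ell^m$ by
\begin{equation}\label{eq:label}
 \theta_i=\zeta^{s_{v,i}}(1+c_i\xi)^{1/\ell}\quad\text{in }K_v,
\end{equation}
where the last factor is the sum of the series. We write $x_+=\max(x,0)$.

\begin{proposition}\label{prop:balance}
Let $G=\F_\ell^t$ with $t$ even, and put $d=|G|$. Suppose that $d\ge m^2$ and
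$h\ge d^4\LL$. Let $\phi:\F_\ell^m\to G$ be a surjective linear map, and let
$\mu_s$ be the total weight of the near places with $\phi(s_v)=s$. Then
\[
 \sum_{s\in G}(\mu_s-w/d)_+^2\ll\frac{m^2\LL h}{\sqrt d}.
\]
\end{proposition}

Choose a rational $\tau$ between $\tau_0/2$ and
$\tau_0=(\LL/h)^{1/2}d^{-1/4}$, and put $T=1/(\sqrt d\,\tau)$. Then
$\tau\le d^{-2}$ and $T\ge1$. By duality it suffices to prove that
\begin{equation}\label{eq:goal}
 \sum_s b_s(\mu_s-w/d)\ll m\tau h+m\LL T
\end{equation}
for all rational $b_s\ge0$ with $\sum_sb_s^2\le1$. We fix such numbers for the
next three sections, and put $b=d^{-1}\sum_sb_s\le d^{-1/2}$.

\section{An auxiliary function on a product of curves}

Let $E$ be the set of $e\in\{0,\ldots,\ell-1\}^m$ for which the character
$s\mapsto\zeta^{e\cdot s}$ of $\F_\ell^m$ has the form $\chi_e\circ\phi$. The
$\chi_e$ are the $d$ characters of $G$. Put
\[
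 \eta_e(z)=\prod_{i=1}^m(1+c_iz)^{e_i/\ell}\in\Z[[z]].
\]
The $c_i$ are distinct and nonzero. By Kummer theory, the $\eta_e$ with $e\in E$
form a basis over $K(z)$ of the function field of a smooth projective
geometrically connected curve $C$. Write $y_e$ for $\eta_e$ regarded as a
function on $C$. The cover $z:C\to\mathbb P^1$ has Galois group $G$, acting by
$y_e(sx)=\chi_e(s)y_e(x)$. It is unramified away from $\infty$ and the points
$-1/c_i$, so its genus $g$ satisfies
\begin{equation}\label{eq:genus}
 2g-2\le(m-1)d.
\end{equation}
There are points $O,P\in C(K)$ with $z(O)=0$, $y_e(O)=1$ and $z(P)=\xi$,
$y_e(P)=\prod_i\theta_i^{e_i}$.

For $(x,x')\in C\times C$ write $u=z(x)$ and $z=z(x')$. Let $L_1,L_2$ be the
polar divisors of $u,z$, and let $\Gamma_s=\{(x,sx)\}$. Then
\[
 L_1^2=L_2^2=0,\qquad L_1\cdot L_2=d^2,\qquad L_i\cdot\Gamma_s=d,\qquad
 \Gamma_s^2=2-2g.
\]
The $\Q$-divisor $\Gamma=\sum_sb_s\Gamma_s-b(L_1+L_2)$ is orthogonal to $L_1$
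and $L_2$. Distinct graphs meet nonnegatively, so the Hodge index theorem and
\eqref{eq:genus} give
\[
 0\le-\Gamma^2=2b^2d^2-\Bigl(\sum_sb_s\Gamma_s\Bigr)^2\le(m+1)d.
\]
Put $\tau'=(\sqrt d-\Gamma^2)/(2d^2\tau)$, a rational number with
$0<\tau'\le m/(d\tau)$. With $D_1=\tau'+b$ and $D_2=\tau+b$, define
\[
 Z=\tau'L_1+\tau L_2-\Gamma=D_1L_1+D_2L_2-\sum_sb_s\Gamma_s.
\]
Its intersection numbers are
\begin{equation}\label{eq:Z}
 Z^2=\sqrt d,\qquad Z\cdot(\{x\}\times C)=d\tau,\qquad
 Z\cdot(C\times\{x\})=d\tau'.
\end{equation}

Let $n$ tend to infinity through integers for which $nD_1$, $nD_2$ and all
$nb_s$ are integral, with the other data fixed. Serre duality and \eqref{eq:Z}
show that $H^2(nZ)=0$ for large $n$. Riemann--Roch then gives
\begin{equation}\label{eq:RR}
 \dim H^0(nZ)\ge n^2\sqrt d/3.
\end{equation}
A function $R(z)y_e$ has no pole over the affine line exactly when $R$ is a
polynomial. Decomposing under $G\times G$, we see that $H^0(nZ)$ consists of the
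functions
\[
 F=\sum f_{\alpha\beta ee'}\,u^\alpha z^\beta y_e(x)y_{e'}(x'),\qquad
 \alpha+\tfrac1\ell\textstyle\sum_ie_i\le nD_1,\quad
 \beta+\tfrac1\ell\sum_ie'_i\le nD_2,
\]
with $\alpha,\beta\ge0$, that vanish to order at least $nb_s$ along each
$\Gamma_s$. The number $U$ of coefficients satisfies $\log U=o(n)$. At $(O,sO)$
the curve $\Gamma_s$ has equation $z=u$, and $F$ has the expansion
\[
 F_s(u,z)=\sum f_{\alpha\beta ee'}\,\chi_{e'}(s)\,
 u^\alpha z^\beta\eta_e(u)\eta_{e'}(z).
\]
The vanishing condition is therefore $(z-u)^{nb_s}\mid F_s$.

We write this as a linear system. Put $p(u)=\prod_i(1+c_iu)$ and
$p_i=p/(1+c_iu)$. The condition says that the coefficient of $X^j$ in
$F_s(u,u+pX)$ is zero for $j<nb_s$. In this coefficient, the unknown
$f_{\alpha\beta ee'}$ is multiplied by
\begin{equation}\label{eq:entry}
 \chi_{e'}(s)\,u^\alpha\eta_e(u)\eta_{e'}(u)\cdot
 [X^j]\Bigl((u+pX)^\beta\prod_i(1+c_ip_iX)^{e'_i/\ell}\Bigr).
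\end{equation}
Here $\eta_e\eta_{e'}$ is some $\eta_{e''}$ times a product of distinct factors
of $p$. Thus \eqref{eq:entry} is $\chi_{e'}(s)\eta_{e''}$ times a polynomial in
$\Z[u]$ of degree at most $n(D_1+D_2+mb_s)$. Call the sum of the absolute values
of the coefficients of a polynomial its length. The polynomials $p$ and $c_ip_i$
have length at most $A=(1+H)^m$. Evaluating the majorant
$(1+AX)^\beta(1-AX)^{-m}$ at $X=1/(2A)$ shows that our polynomial has length at
most $2^{nD_2+m}(2A)^{nb_s}$.

Now separate the $d$ functions $\eta_{e''}$ and the powers of $u$. Since
$D_1+D_2+mb_s\ll m/(d\tau)$, each $s$ contributes $O(n^2b_sm/\tau)$ equations
with coefficients in $\Z[\zeta]$. For large $n$, each has logarithmic height
$O(n(D_2+b_s\LL))$, using Euclidean norms at infinity. Also
$\sum_sb_sD_2=db(b+\tau)\le2$. The sum of the heights of all the equations is
therefore $O(n^3m\LL/\tau)$.

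We use Siegel's lemma in the form of Bombieri and Vaaler \cite{BV}. If a
homogeneous linear system over $K$ has a solution space of dimension $\delta>0$,
it has a nonzero solution whose projective logarithmic height is at most
$\delta^{-1}$ times the sum of the heights of the equations, plus $O_K(1)$. By
\eqref{eq:RR} we obtain a nonzero $F\in H^0(nZ)$ with
\begin{equation}\label{eq:siegel}
 h(F):=\sum_v\kappa_v\log|F|_v\ll nm\LL T,\qquad
 |F|_v=\max|f_{\alpha\beta ee'}|_v.
\end{equation}

\section{A zero estimate along an orbit}

At each of the $d$ points $(\sigma O,\sigma P)$, $\sigma\in G$, the functions
$u$ and $z-\xi$ are local coordinates. Give them weights $1$ and $\rho=T/\tau$.
Let $\nu_\sigma$ denote the least weight of a monomial in the expansion of a
function, or of a local equation of a divisor. For two germs without a common
factor, the local intersection number satisfies
\begin{equation}\label{eq:local}
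 I_\sigma(f_1,f_2)\ge\nu_\sigma(f_1)\nu_\sigma(f_2)/\rho.
\end{equation}
Indeed, write $\rho=\rho_1/\rho_2$ with positive integers and substitute
$u=X^{\rho_2}$, $z-\xi=Y^{\rho_1}$. This multiplies the intersection number by
$\rho_1\rho_2$ and produces germs of multiplicities $\rho_2\nu_\sigma(f_i)$.

Let $Y\subset C\times C$ be an irreducible curve over $\overline K$ which is not
a fibre of either projection, and put $\delta_Y=Y\cdot(\{x\}\times C)$.
Differentiating local equations of $Y$ in the first variable gives a section of
$\mathcal O(Y)\otimes\mathrm{pr}_1^*\Omega_C^1$ on $Y$. It is nonzero because
the second projection is nonconstant on $Y$, and it has $Y^2+(2g-2)\delta_Y$
zeros. For a local equation $f$ we have
$\nu_\sigma(\partial_uf)\ge\nu_\sigma(f)-1$. Restricting $f$ to $u=0$ gives
$\nu_\sigma(Y)\le\rho\delta_Y$. Hence \eqref{eq:local} and \eqref{eq:genus}
yield
\[
 \frac1\rho\sum_\sigma\nu_\sigma(Y)^2
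 \le Y^2+(2g-2)\delta_Y+\frac1\rho\sum_\sigma\nu_\sigma(Y)
 \le Y^2+md\,\delta_Y.
\]

Write the effective divisor $\operatorname{div}F+nZ$ as $\mathcal Y+\Phi$, where
$\Phi$ is a sum of fibres and $\mathcal Y=\sum e_YY$ contains none. Fibres are
nef, so \eqref{eq:Z} gives $\mathcal Y^2\le n^2\sqrt d$ and
$\sum e_Y\delta_Y\le nd\tau$. Use the preceding inequality for each component,
and \eqref{eq:local} for each pair of distinct components. The result is
\[
 \frac1\rho\sum_\sigma\nu_\sigma(\mathcal Y)^2
 \le\mathcal Y^2+md\sum e_Y^2\delta_Y
 \le n^2(\sqrt d+md^3\tau^2)\le2n^2\sqrt d.
\]
Since $\rho=\sqrt d\,T^2$, the mean of $\nu_\sigma(\mathcal Y)$ over $\sigma$ is
at most $\sqrt2\,nT$.

A fibre passes through at most one of our $d$ points. The fibres
$\{x\}\times C$ have total multiplicity at most $nd\tau'$ in $\Phi$, so they add
at most $n\tau'\le nT$ to the mean. The fibres $C\times\{x\}$ have total
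multiplicity at most $nd\tau$, so they add at most $\rho n\tau=nT$. Our points
lie outside the support of $Z$, because $\xi\ne0,\infty$. It follows that
$\nu_\sigma(F)\le4nT$ for some $\sigma$.

Replace $F(x,x')$ by $F(\sigma x,\sigma x')$. As $G$ is abelian, this preserves
$H^0(nZ)$, and it multiplies the coefficients by roots of unity. We may thus
assume that the expansion of $F$ at $(O,P)$ has a term of least weight
\begin{equation}\label{eq:term}
 \Omega\,u^I(z-\xi)^J,\qquad\Omega\in K^\times,\quad I\le4nT,\quad J\le4n\tau.
\end{equation}

\section{The product formula}

Put $B_v=1$ at finite places and $B_v=4^mU(4H)^{I+J+2n}$ at archimedean places.
Also put
\[
 Y_v=\max_e|y_e(P)|_v\ge1,\qquad
 \Theta_v=\max\bigl(1,\max_i|1+c_i\xi|_v^{-1}\bigr).
\]
The expansion of $y_e$ at $P$ is
\[
 y_e(P)\prod_i\Bigl(1+\frac{c_i(z-\xi)}{1+c_i\xi}\Bigr)^{e_i/\ell}.
\]
Consequently, at every place,
\begin{equation}\label{eq:far}
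 |\Omega|_v\le B_v|F|_v\,Y_v\max(1,|\xi|_v)^{nD_2}\,\Theta_v^J.
\end{equation}
At finite places this follows from the integrality of the binomial series. At
archimedean places it is Cauchy's inequality with radii $1/(2H)$ in $u$ and
$1/(2H\Theta_v)$ in $z-\xi$.

Now let $v$ be near and put $s=\phi(s_v)$. By \eqref{eq:label},
$y_e(P)=\chi_e(s)\eta_e(\xi)$ in $K_v$. The expansion of $F$ at $(O,P)$ is
therefore the Taylor series of $F_s$ at $(0,\xi)$. Write
$F_s=(z-u)^{nb_s}\widetilde F$. At $(0,\xi)$ the first factor is $\xi^{nb_s}$
plus terms of positive weight. Since \eqref{eq:term} has least weight,
$\Omega=\xi^{nb_s}\widetilde\Omega$, where $\widetilde\Omega$ is the coefficient
of $u^I(z-\xi)^J$ in $\widetilde F$. We claim that
\begin{equation}\label{eq:near}
 |\Omega|_v\le B_v|F|_v\,|\xi|_v^{nb_s}.
\end{equation}
If $v$ is finite, apply Gauss's lemma to each homogeneous part of $F_s$. It
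bounds the coefficients of $\widetilde F$ by $|F|_v$, and re-expansion at
$(0,\xi)$ preserves this bound. If $v$ is archimedean, then on the torus
$|u|=1/(4H)$, $|z|=1/(2H)$ we have $|\widetilde F|\le4^mU|F|_v(4H)^{nb_s}$. The
maximum principle extends this bound to the bidisc, and Cauchy's inequality at
$(0,\xi)$ with both radii $1/(4H)$ proves the claim.

Apply the product formula to $\Omega$, using \eqref{eq:near} at near places and
\eqref{eq:far} elsewhere. We have
$\sum_v\kappa_v\log\Theta_v\le m(h+\log(2H))$, and the $Y_v$ do not depend on
$n$. Thus
\[
 n\sum_sb_s\mu_s\le h(F)+nD_2h+Jm(h+\log(2H))+(I+J+2n)\log(4H)+o(n).
\]
Insert \eqref{eq:siegel} and \eqref{eq:term}, divide by $n$, and let
$n\to\infty$. Since $D_2=b+\tau$, we find
\[
 \sum_sb_s\mu_s\le bh+O(m\tau h+m\LL T).
\]
By \eqref{eq:weights} we may replace $bh$ by $bw=\sum_sb_sw/d$. This proves
\eqref{eq:goal} and Proposition~\ref{prop:balance}.
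\qed

\section{Random cuts}\label{sec:cuts}

We now choose the parameters. Put
\[
 m=\bigl\lceil C_2\bigl(\log(2+\omega(q))+\log\log N\bigr)\bigr\rceil,
\]
and let $d=\ell^t$ be the least power of $\ell^2$ exceeding $C_1(m^2\LL)^6$.
Here $C_1\ge128$ is large in terms of $\ell$, and $C_2$ is so large in terms of
$C_1$ and $\ell$ that
\begin{equation}\label{eq:many}
 \ell^m\ge W^2d^3.
\end{equation}
If $C$ is large enough, the hypothesis of Theorem~\ref{thm:height} provides the
indices $n_0,\ldots,n_m$. Suppose, for a contradiction, that $h\ge d^4\LL$. Put
$V=\sum_vw_v^2$. By \eqref{eq:weights} and Cauchy--Schwarz, $V\gg h$ and
$w^2\le WV$.

Choose a linear map $\phi:\F_\ell^m\to G$ and an element $s\in G$ uniformly and
independently. Consider the real random variable
\[
 X=\sum_{\phi(s_v)=s}w_v-\frac wd
  =\frac1d\sum_v\sum_{\chi\ne1}w_v\,\chi(\phi(s_v)-s),
\]
where $\chi$ runs over the characters of $G$. This is a combination, with
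nonnegative coefficients, of characters of the group of pairs $(\phi,s)$. Every
term in the expansion of a moment of $X$ is therefore nonnegative. In particular
$\E X^3\ge0$, and the diagonal terms give $\E X^2\ge(d-1)V/d^2\ge V/(2d)$. Hence
\begin{equation}\label{eq:moment}
 \bigl(V/(2d)\bigr)^{3/2}\le\E|X|^3=2\E X_+^3-\E X^3\le2\E X_+^3.
\end{equation}

The map $\phi$ fails to be surjective with probability at most $d/\ell^m$. By
\eqref{eq:many}, this event contributes at most $2w^3d/\ell^m\le2V^{3/2}/d^2$ to
the right side of \eqref{eq:moment}, which is at most half of the left side. Let
$\Lambda^2$ be the largest value, over surjective $\phi$, of the sum in
Proposition~\ref{prop:balance}. The surjective maps contribute at most
$2\Lambda^3/d$. It follows that $\Lambda^2\gg Vd^{-1/3}$, and so
\[
 hd^{-1/3}\ll\Lambda^2\ll m^2\LL h\,d^{-1/2}.
\]
This says that $d\ll(m^2\LL)^6$, which is false when $C_1$ is large.

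We conclude that $h<d^4\LL\ll m^{73}(\log N)^{25}$. Since $\omega(q)\ll1+h$, we
have $m\ll\log(2+h)+\log\log N$, and therefore $h\ll(\log N)^{26}$. This proves
Theorem~\ref{thm:height}.
\qed

\section{An abelian surface from three sixth powers}

Suppose that $q\ge1$, $\gcd(a,q)=1$, and the progression contains three positive
sixth powers. We show that
\begin{equation}\label{eq:apriori}
 \log q\ll N^{144}.
\end{equation}

We use the following case of \cite[Theorem~B(i)]{vKK}, which rests on Serre's
modularity conjecture, proved by Khare and Wintenberger. Let $A$ be an abelian
surface over a number field $L$. Suppose that $L$ is unramified, and $A$ has
good reduction, outside the primes dividing an integer $M$. Suppose also that
$\operatorname{End}_L(A)\otimes\Q$ contains a quadratic field, and that every
$\operatorname{Gal}(\overline\Q/\Q)$-conjugate of $A$ has an isogeny to $A$ over
$\overline\Q$ compatible with the action of that field. Then the stable Faltings
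height satisfies
\begin{equation}\label{eq:vkk}
 h_F(A)\le C([L:\Q])\,\rad(M)^{48}.
\end{equation}

Let $\mathcal O$ be a maximal order in the rational quaternion algebra of
discriminant $6$. Let $X^*$ be the quotient, by its Atkin--Lehner group, of the
Shimura curve over $\Q$ that classifies abelian surfaces with an
$\mathcal O$-action. Two such surfaces with the same image in $X^*$ are related
by an $\mathcal O$-linear isogeny. The curve $X^*$ is uniformized by the
$(2,4,6)$ triangle group and is isomorphic to $\mathbb P^1$ over $\Q$, with
rational elliptic points \cite[Section~3.1]{Elkies}. Choose the coordinate $t$
so that the points of orders $6,2,4$ are $0,1,\infty$. Adding a level structure
gives a smooth projective curve $Y$, over a fixed number field, that carries a
universal abelian surface. The map $Y\to X^*$ has ramification indices $6,2,4$
above $0,1,\infty$ and is unramified elsewhere.

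Map the smooth projective curve $\mathcal F:x^6+y^6=1$ to $X^*$ by
\[
 t=4x^6y^6,\qquad 1-t=(x^6-y^6)^2.
\]
The ramification indices above $0,1,\infty$ are divisible by $6,2,12$. By
Abhyankar's lemma, the normalization $Y'$ of $\mathcal F\times_{X^*}Y$ is finite
\'etale over $\mathcal F$. Fix an integer $M_0$ divisible by $6$ such that this
cover extends to a finite \'etale cover of projective schemes over $\Z[1/M_0]$,
and the abelian surface on $Y'$ extends to an abelian scheme.

Let $x_i^6=a+qn_i>0$ with $n_1<n_2<n_3$, and let $\Delta\le N^3$ be the product
of the three differences of these indices. The equations
\[
 x^6=\frac{(n_3-n_2)x_1^6}{(n_3-n_1)x_2^6},\qquad
 y^6=\frac{(n_2-n_1)x_3^6}{(n_3-n_1)x_2^6}
\]
define a point of $\mathcal F$ over a field of degree at most $36$, unramified
outside $6\Delta$. By the Chevalley--Weil theorem it lifts to $Y'(L)$, where $L$
has bounded degree and is unramified outside $M_0\Delta$. The fibre $A$ at this
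lift has good reduction outside $M_0$, by projectivity. Since $t$ is rational,
every conjugate of $A$ is $\mathcal O$-linearly isogenous to $A$. We may
therefore apply \eqref{eq:vkk} with any quadratic subfield of
$\mathcal O\otimes\Q$, and obtain $h_F(A)\le C\Delta^{48}$ with $C$ absolute.

The family on $Y'$ has no degenerate fibre and is nonconstant on each component.
Its Hodge bundle is thus ample, and $h_F$ is a Weil height for that bundle
\cite[Section~3]{Faltings}. Hence $h(x^6)\ll\Delta^{48}$. Finally, $x_2^6>q$ and
$\gcd(x_1^6,x_2^6)$ divides $n_2-n_1$, so $h(x^6)\ge\log q-2\log N$. This proves
\eqref{eq:apriori}.

\section{The power congruence}

Implied constants now depend on $k$, and $C=C(k)$ may increase from line to
line. We may assume $N\ge3$ and, reading the progression backwards if needed,
$q\ge1$. If a prime $p$ divides both $a$ and $q$, every $k$th power in the
progression is divisible by $p^k$. Keep only the terms divisible by $p^k$ and
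divide them by $p^k$. We get a progression of length at most $N$ with equally
many $k$th powers, whose difference $q/\gcd(q,p^k)$ is a proper divisor of $q$.
Repeating this step, we reduce to the case $\gcd(a,q)=1$.

The $k$th roots being counted lie in an interval of length $(qN)^{1/k}$ and
satisfy $x^k\equiv a\pmod q$. Therefore
\begin{equation}\label{eq:classes}
 Q_k(N;q,a)\le r_k(q)\bigl(1+q^{1/k-1}N^{1/k}\bigr).
\end{equation}
If $q\le N^2$, then $\omega(q)\ll\log N/\log\log N$. So \eqref{eq:classes} gives
\eqref{eq:refined}, even without its last term.

Suppose that $q>N^2$. Start with the exact power of $2$ in $q$, and multiply by
further exact prime power divisors until the product $q_1$ exceeds $N^2$. Then
$r_k(q_1)\le N^{C/\log\log N}$, and $q_2=q/q_1$ is odd and coprime to $q_1$. Let
$x_1,\ldots,x_R$ be the roots in one class modulo $q_1$. They occupy at most $k$
classes modulo each prime power dividing $q_2$. At least $R^2/k-R$ ordered pairs
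of distinct roots are therefore congruent modulo that prime power. Comparing the
divisibility of $\prod_{i\ne j}|x_i-x_j|$ with its size gives
\[
 R(R-1)\log q_1+\Bigl(\frac{R^2}k-R\Bigr)\log q_2\le\frac{R(R-1)}k\log(qN).
\]
Since $(1-1/k)\log q_1-(\log N)/k\ge(\log N)/2$, this forces
$R\le1+2\log q/\log N$. Summing over the classes modulo $q_1$, we obtain
\begin{equation}\label{eq:large}
 Q_k(N;q,a)\le N^{C/\log\log N}\log q.
\end{equation}

Apply Theorem~\ref{thm:height} with a prime $\ell\mid k$. Either
$Q_k(N;q,a)\ll\log(2+\omega(q))+\log\log N$, or $\log q\ll(\log N)^{26}$ and we
use \eqref{eq:large}. In both cases \eqref{eq:refined} follows. If $6\mid k$,
then either there are at most three $k$th powers, or \eqref{eq:apriori} gives
$\log(2+\omega(q))\ll\log N$. The last term of \eqref{eq:refined} can then be
absorbed in the second.

It remains to identify the constant. Choose $q_0=q_0(k)$ such that
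$r_k(q)q^{1/k-1}\le1/2$ for $q>q_0$. For $q\le q_0$, inequality
\eqref{eq:classes} gives $Q_k(N;q,a)\le\gamma_kN^{1/k}+O(1)$. For $q>q_0$, the
first two terms of \eqref{eq:refined} sum to at most $N^{1/k}+O(1)$, and
$\gamma_k\ge1$. This proves Theorem~\ref{thm:all} and the upper bound in
Theorem~\ref{thm:six}. For the lower bound, take $a=1$ and a difference $q$
attaining $\gamma_k$. The positive integers $x\le(1+q(N-1))^{1/k}$ with
$x^k\equiv1\pmod q$ number $\gamma_kN^{1/k}+O(1)$, and each gives a term of the
progression. This proves Theorem~\ref{thm:six}.
\qed

\begin{thebibliography}{99}

\bibitem{Alpoge} L. Alp\"oge, \emph{Modularity and effective Mordell I},
arXiv:2109.07917.

\bibitem{TSD} E. Bombieri, \emph{On the Thue--Siegel--Dyson theorem},
Acta Math. \textbf{148} (1982), 255--296.

\bibitem{Weil} E. Bombieri, \emph{On Weil's ``th\'eor\`eme de
d\'ecomposition''}, Amer. J. Math. \textbf{105} (1983), 295--308.

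\bibitem{Gm} E. Bombieri, \emph{Effective Diophantine approximation on
$\mathbb G_m$}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{20} (1993), 61--89.

\bibitem{BGP} E. Bombieri, A. Granville and J. Pintz, \emph{Squares in
arithmetic progressions}, Duke Math. J. \textbf{66} (1992), 369--385.

\bibitem{BV} E. Bombieri and J. Vaaler, \emph{On Siegel's lemma},
Invent. Math. \textbf{73} (1983), 11--32.

\bibitem{BZ} E. Bombieri and U. Zannier, \emph{A note on squares in arithmetic
progressions, II}, Rend. Lincei Mat. Appl. \textbf{13} (2002), 69--75.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{On the number of $k$th powers
inside arithmetic progressions}, arXiv:1811.11919.

\bibitem{CG} J. Cilleruelo and A. Granville, \emph{Lattice points on circles,
squares in arithmetic progressions and sumsets of squares}, Additive
Combinatorics, CRM Proc. Lecture Notes \textbf{43} (2007), 241--262.

\bibitem{CMY} E. Croot, J. Mao and C. H. Yip, \emph{Hilbert cubes in sets with
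arithmetic properties}, arXiv:2603.14654.

\bibitem{Elkies} N. D. Elkies, \emph{Shimura curve computations}, Algorithmic
Number Theory, Lecture Notes in Comput. Sci. \textbf{1423} (1998), 1--47.

\bibitem{Faltings} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche
Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem{HT} L. Hajdu and Sz. Tengely, \emph{Powers in arithmetic progressions},
Ramanujan J. \textbf{55} (2021), 965--986.

\bibitem{vKK} R. von K\"anel and A. Kret, \emph{Integral points on coarse
Hilbert moduli schemes}, arXiv:2307.06944.

\bibitem{KS} S. V. Konyagin and T. Steger, \emph{On polynomial congruences},
Math. Notes \textbf{55} (1994), 596--600.

\bibitem{Kravatskiy} A. Kravatskiy, \emph{Rudin's conjecture on squares in
arithmetic progressions from the $abc$ conjecture}, arXiv:2611.37753.

\bibitem{Novakovic} S. Novakovi\'c, \emph{A comment on the number of $k$-th
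powers inside arithmetic progressions}, arXiv:2607.15895.

\bibitem{Rudin} W. Rudin, \emph{Trigonometric series with gaps},
J. Math. Mech. \textbf{9} (1960), 203--227.

\bibitem{Dyson} P. Vojta, \emph{Dyson's lemma for products of two curves of
arbitrary genus}, Invent. Math. \textbf{98} (1989), 107--113.

\bibitem{Vojta} P. Vojta, \emph{Siegel's theorem in the compact case},
Ann. of Math. (2) \textbf{133} (1991), 509--548.

\bibitem{Cuboids} \emph{An explicit conditional height bound for perfect
cuboids}, arXiv:2612.17510.

\end{thebibliography}
\end{document}
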